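\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{observation}[definition]{Observation}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{claim}[definition]{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\str}[1]{\mathfrak{#1}}
\newcommand{\Kr}[1]{\mathrm{Kr}[#1]}
\newcommand{\KS}{\Kr{\forall\exists\forall\exists^*}}
\newcommand{\KO}{\Kr{\forall\exists\forall\exists}}
\newcommand{\pt}[1]{\langle #1\rangle}
\newcommand{\runin}[1]{\par\medskip\noindent\emph{#1}}

\title{Decidability of the Krom Class $\forall\exists\forall\exists^*$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

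\begin{abstract}
\noindent
A Krom sentence is a prenex first-order sentence, without equality or function symbols, whose matrix is a conjunction of clauses with at most two literals. It has been known since 1973 which quantifier prefixes make satisfiability of Krom sentences decidable, with the exception of the prefixes $\forall\exists\forall\exists^n$, $n\geq 1$. We prove that satisfiability is decidable for these prefixes, uniformly in $n$. This completes the classification. The proof resembles the table-by-table construction of models for the uniform one-dimensional fragment, in a setting where the role of an element is played by an infinite orbit of a Skolem function. The conditions under which the construction succeeds are checked by means of vector addition systems with nested zero tests. We also show that the problem is $\mathrm{PSPACE}$-hard already for the prefix $\forall\exists\forall\exists$ and Horn clauses.
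\end{abstract}

\section{Introduction}

Prenex sentences in conjunctive normal form with at most two literals per clause are named after Krom, who proved their satisfiability problem undecidable \cite{Kro70}. Their classification by quantifier prefix, in logic without equality and function symbols, is a part of the classical decision problem \cite{BGG97}. Maslov proved decidability for the prefixes $\exists^*\forall^*\exists^*$ \cite{Mas64}. The prefixes $\exists\forall\exists\forall$ and $\forall\exists\exists\forall$ were shown to give undecidable classes in \cite{Aan71}; see also \cite{Bor71}. Aanderaa and Lewis \cite{AL73} proved undecidability for $\forall\forall\exists\forall$ and $\forall\exists\forall\forall$, and decidability for $\forall\exists\forall$. The last class was later shown to be $\mathrm{NLOGSPACE}$-complete \cite{DL84}. These results cover every prefix except $\forall\exists\forall\exists^n$ with $n\geq 1$. That case was left open in \cite{AL73}, and to the best of our knowledge it has \emph{remained open even for $n=1$}.

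The difficulty is best seen by reading clauses as instructions of a counter machine, as in \cite{Aan71,Bor71}. Let $f$ be the Skolem function for $u$ in $\forall x\exists u\forall y$. An atom $P(f^a(s),f^b(t))$ stores two counters, which clauses can increment and decrement. A leading existential quantifier provides a constant, and with it a test for zero. A trailing one provides a binary function $g$. A term $g(s,t)$ is not a successor, so it also acts as a zero, but a clause can recognize this zero only while the other arguments are tied to $s$ and $t$. Moreover, $g(s,t)$ saves a pair of counter values for later use, and such terms can be nested to any depth.

Our model construction resembles the one in the work of Kiero\'nski and Kuusisto \cite{KK14} on the \emph{uniform one-dimensional fragment}, a logic introduced in \cite{HK14}. Extending the method of \cite{GKV97}, they describe a structure by the $1$-types of its elements and the \emph{tables} of its finite sets of elements. Uniformity means that a quantifier-free formula inspects at most one table, besides $1$-types and equalities. A model can therefore be built by first filling in the tables that witnesses need, taking care that no conflict arises, and then copying all other tables from a structure already at hand. Krom sentences are not uniform: one clause may mention both $P(x,y)$ and $P(u,y)$. However, once the clauses that create witnesses are set apart, they \emph{become uniform if a whole $f$-orbit is regarded as one element}. The $1$-types and tables are then infinite, and the main task is to find a finite amount of information about them that rules out conflicts.

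We prove that \emph{satisfiability of Krom sentences with prefix $\forall\exists\forall\exists^*$ is decidable}. It follows that a prefix gives a decidable Krom class if and only if it has the form $\exists^*\forall^*\exists^*$ or $\forall\exists\forall\exists^*$. Section~\ref{sec:cert} shows that a sentence is satisfiable exactly when it has a finite certificate of a certain kind. Section~\ref{sec:dec} shows how to check a certificate. This leads to two-counter machines with tests such as $a\leq b\leq 2a$, which we simulate by vector addition systems with nested zero tests. We rely here on theorems of Leroux and Sutre \cite{LS04} and of Reinhardt \cite{Rei08}.

The trailing quantifier does change the complexity. In Section~\ref{sec:hard} we use a technique of G\"oller and Lohrey \cite{GL13} to prove $\mathrm{PSPACE}$-hardness for the prefix $\forall\exists\forall\exists$. We do not obtain an upper complexity bound, and we do not treat finite satisfiability.

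\section{Preliminaries}

For a word $\Pi$ over $\{\forall,\exists\}$, let $\Kr{\Pi}$ be the set of prenex sentences with prefix $\Pi$ whose matrix is a conjunction of clauses with one or two literals. Relation symbols may have any arity. Equality, constants and function symbols are not allowed. We write $\KS$ for the union of the sets $\Kr{\forall\exists\forall\exists^n}$. By adding a vacuous quantifier we may always assume $n\geq 1$.

Given $n$, let $H$ be the set of ground terms over a constant $o$, a unary symbol $f$ and binary symbols $g_1,\ldots,g_n$. We write $f^as$ for the result of applying $f$ to $s$ exactly $a$ times. A \emph{root} is a term that does not begin with $f$. Each $s\in H$ has a unique presentation $f^aw$ with $w$ a root. We call $a$ the \emph{height} of $s$, and the set $\{f^kw : k\in\N\}$ its \emph{ray}. The terms $g_1(s,t),\ldots,g_n(s,t)$ are the roots of $n$ different rays, none of which contains $s$ or $t$.

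We identify $\neg\neg\ell$ with $\ell$. A set of implications between propositional literals that is closed under contraposition is viewed as a directed graph on the literals, its \emph{implication graph}. Paths may have length zero. The set is satisfiable iff there is no literal $\ell$ with a path from $\ell$ to $\neg\ell$ and a path from $\neg\ell$ to $\ell$. For finite sets see \cite{APT79}; the general case follows by compactness.

A subset of $\N^k$ is \emph{linear} if it has the form $\mathbf{b}+\N\mathbf{p}_1+\cdots+\N\mathbf{p}_r$ with $\mathbf{b},\mathbf{p}_j\in\N^k$. The vectors $\mathbf{p}_j$ are its \emph{periods}. A \emph{semilinear} set is a finite union of linear sets. The semilinear sets are, effectively, the sets definable in Presburger arithmetic \cite{GS66}, which is decidable. We use the same terminology when some coordinates range over fixed finite sets.

A \emph{vector addition system with states} (VASS) with $k$ counters is a finite directed graph whose edges are labelled by vectors in $\mathbb{Z}^k$. A configuration consists of a vertex and a vector in $\N^k$. Traversing an edge adds its label to the vector, and is allowed if the result is in $\N^k$. A VASS \emph{with nested zero tests} may also have edges labelled by numbers $j\leq k$. Such an edge leaves the counters unchanged, and may be traversed only if the first $j$ counters are all zero.

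\begin{theorem}[\cite{LS04}]\label{thm:LS}
The binary reachability relation on the configurations of a VASS with two counters is semilinear, and can be computed from the VASS.
\end{theorem}

\begin{theorem}[\cite{Rei08}; see also \cite{GCL25}]\label{thm:R}
Given a VASS with nested zero tests and two configurations, it is decidable whether the second is reachable from the first.
\end{theorem}

\section{Certificates of satisfiability}\label{sec:cert}

We begin with a normal form that uses only binary relation symbols. Given finitely many such symbols $P$, let $\LL$ consist of the atoms $P(x,y)$ and $P(y,x)$ and their negations. For $L\in\LL$, we write $L(s,t)$ for the result of substituting $s,t$ for $x,y$. A \emph{rule} is a universally quantified implication between two literals. We use the following kinds of rules, where $E,K,L,L'\in\LL$.
\begin{align*}
&\text{\emph{Steps}:} && L(f^ax,f^by)\to L'(f^cx,f^dy), && a,b,c,d\in\N.\\
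&\text{\emph{Projections}:} && L(x,y)\to K(x,x).\\
&\text{\emph{Links}:} && E(x,y)\to L(v,g_i(x,y)), && v\in\{x,y,g_1(x,y),\ldots,g_n(x,y)\}.
\end{align*}
A link is \emph{outer} if $v\in\{x,y\}$. We write $v[s,t]$ for the value of $v$ at $(x,y)=(s,t)$.

Every set of rules is tacitly closed under contraposition and under exchanging the names $x$ and $y$. The contrapositive of a step is a step. The contrapositive of a projection has the form $K(x,x)\to L(x,y)$ and is called a \emph{lift}. The word \emph{link} always refers to a rule written as displayed. A \emph{system} is a finite set of steps, projections and links, with their contrapositives. By Herbrand's theorem, a system is satisfiable iff it has a model on $H$.

\begin{proposition}\label{prop:nf}
From a sentence $\varphi\in\KS$ one can compute a system that is satisfiable iff $\varphi$ is.
\end{proposition}

\begin{proof}
Let $\varphi=\forall x\exists u\forall y\exists z_1\ldots\exists z_n\,M$. For an atom $A$ of $M$ and $s,t\in H$, let $A[s,t]$ result from substituting $s,fs,t,g_i(s,t)$ for $x,u,y,z_i$. Take a binary symbol $P_A$ for each $A$. For atoms $A,B$ of $M$, possibly equal, put
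\[
\rho_{AB}=\bigl\{\bigl((s,t),(s',t')\bigr) : A[s,t]=B[s',t']\bigr\}.
\]
By Herbrand's theorem, $\varphi$ is satisfiable iff the symbols $P_A$ can be interpreted on $H$ so that
\begin{enumerate}\itemsep0pt
\item[(a)] $M$, with each $A$ replaced by $P_A(x,y)$, holds for all $x,y$, and
\item[(b)] $P_A(s,t)$ implies $P_B(s',t')$ whenever $((s,t),(s',t'))\in\rho_{AB}$.
\end{enumerate}
Condition (a) is a set of steps, a unit clause $L$ being written as $\neg L\to L$. It remains to express (b).

Call a relation on $H^2$ \emph{simple} if it is the set of ground instances of
\begin{equation}\label{eq:simple}
\bigl((f^aw_1,f^bw_2),\,(f^cw_3,f^dw_4)\bigr),
\end{equation}
where $w_1,w_2$ are variables, and each of $w_3,w_4$ is a variable or one of the terms $g_i(f^aw_1,f^bw_2)$. The $w_j$ need not be distinct. We show that $\rho_{AB}$ is, effectively, empty or simple or the converse of a simple relation. We may assume that $A$ and $B$ have the same relation symbol.

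Suppose that $A$ and $B$ both contain some variable $z_i$. The largest arguments of $A[s,t]$ then have the form $g_i(s,t)$, and likewise for $B$. Hence $A[s,t]=B[s',t']$ implies $(s,t)=(s',t')$. An equation between two of the terms $s,fs,t,g_i(s,t)$ is always true, or always false, or says $t=s$, or says $t=fs$. So $\rho_{AB}$ is empty or simple.

Otherwise, passing to the converse if necessary, $B$ contains no $z_i$. Write $B$ in new variables $x',u',y'$, replace $u,u'$ by $fx,fx'$, and unify $A$ with $B$, treating the $z_i$ as variables. If there is no unifier, then $\rho_{AB}$ is empty. If there is one, a most general unifier $\sigma$ sends each variable to a term $f^kw$ with $w$ a variable. The relation $\rho_{AB}$ is given by the ground instances of $\sigma$ that also satisfy $z_i=g_i(x,y)$ for all $i$. Recall that the $g_i(s,t)$ are roots of different rays containing neither $s$ nor $t$. So $\rho_{AB}$ is empty unless the $\sigma(z_i)$ are distinct variables that do not occur in $\sigma(x)$ or $\sigma(y)$. In that case we replace each $\sigma(z_i)$ by $g_i(\sigma(x),\sigma(y))$ and obtain \eqref{eq:simple}.

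Call the maps that send $(s,t)$ to
\[
(t,s),\qquad (fs,t),\qquad (s,s),\qquad (v[s,t],g_i(s,t)),
\]
with $v$ as in a link, and their converses, the \emph{basic relations}. By composing them we can add or remove an initial $f$ in either coordinate, replace either coordinate by an arbitrary term, and test the coordinates for equality. The last two operations come from composing $(s,t)\mapsto(s,s)$ with its converse, in the two possible orders. We can also pass from $(s,t)$ to any pair of terms among $s,t,g_1(s,t),\ldots,g_n(s,t)$.

The relation \eqref{eq:simple} is now the following composition. Remove $f^a$ and $f^b$, test for equality if $w_1=w_2$, and restore $f^a$ and $f^b$. Call the current pair $(s,t)$. Pass to the pair whose first coordinate is $s$, $t$ or $g_i(s,t)$ according as $w_3$ is $w_1$, $w_2$ or a $g_i$-term, and whose second coordinate is chosen in the same way for $w_4$. For any other variable take $s$. Remove $f^a$ or $f^b$ from a coordinate that stands for $w_1$ or $w_2$, and replace a coordinate that stands for another variable by an arbitrary term. Test for equality if $w_3=w_4$. Finally add $f^c$ and $f^d$.

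Thus a nonempty $\rho_{AB}$ is a composition of basic relations $\rho_1,\ldots,\rho_k$, with $k\geq1$. Let $Q_0=P_A$ and $Q_k=P_B$, and let $Q_1,\ldots,Q_{k-1}$ be fresh symbols. Require that $Q_j$ contains the image of $Q_{j-1}$ under $\rho_j$. Each requirement is a step, a projection or a link, or the contrapositive of one. The fresh symbols can be interpreted so as to meet them iff (b) holds for $A,B$.
\end{proof}

We make one further addition. For each outer link $\lambda: E(x,y)\to L(v,g_i(x,y))$, take a fresh symbol $D_\lambda$ and add the projection $E(x,y)\to D_\lambda(v,v)$. Any model of the original system expands to a model of the new one in which
\begin{equation}\label{eq:marker}
\forall x\,\bigl(D_\lambda(x,x)\leftrightarrow\exists y\,L(x,y)\bigr)
\end{equation}
holds for every outer link $\lambda$. Fix a system $\Phi$ obtained in this way. From now on $\LL$ refers to all relation symbols of $\Phi$.

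\runin{Certificates.}
A \emph{certificate} is a pair of sets $T\subseteq\LL^2\times\N^2$ and $X\subseteq\LL\times\N$ that are upward closed in the numerical coordinates. By Dickson's lemma they have finitely many minimal elements, so a certificate is a finite object. Informally, $(E,E',a,b)\in T$ says that $E$ and $E'$ never hold together on a pair with heights $a,b$, and $(K,a)\in X$ says that $K(r,r)$ never holds at height $a$.

A certificate determines a set $\Sigma$ of rules in which no $g_i$ occurs. Its first part is finite, and consists of
\begin{enumerate}\itemsep0pt
\item[(R1)] the steps and projections of $\Phi$;
\item[(R2)] the steps $E(f^ax,f^by)\to\neg E'(f^ax,f^by)$ for the minimal $(E,E',a,b)\in T$.
\end{enumerate}
For every step $L(f^ax,f^by)\to L'(f^cx,f^dy)$ in this part and all $k,l\in\N$, allow a move from $(L,a+k,b+l)$ to $(L',c+k,d+l)$. Let $\Rightarrow$ be the reflexive transitive closure of these moves.

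\begin{observation}\label{obs:walk}
The relation $\Rightarrow$ is effectively semilinear. If $(L,a,b)\Rightarrow(L',c,d)$, then (R1) and (R2) entail the rule $L(f^ax,f^by)\to L'(f^cx,f^dy)$.
\end{observation}

The first statement follows from Theorem~\ref{thm:LS}, since a move is a subtraction followed by an addition. The second follows by induction on the number of moves.

The rest of $\Sigma$ consists of the following rules in one variable, of which there may be infinitely many.
\begin{enumerate}
\item[(R3)] $K(f^ax,f^ax)\to\neg K(f^ax,f^ax)$, for $(K,a)\in X$.
\item[(R4)] $E(f^{h_x}x,f^{h_y}x)\to\neg E'(f^{h_x}x,f^{h_y}x)$, for all outer links
\begin{equation}\label{eq:links}
E(x,y)\to L(v,g_i(x,y)),\qquad E'(x,y)\to L'(v',g_i(x,y))
\end{equation}
of $\Phi$ with the same $i$, and all $h_x,h_y\in\N$ such that
\begin{equation}\label{eq:return}
(L,h_v,0)\Rightarrow(\neg L',h_{v'},0).
\end{equation}
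\item[(R5)] $D_\lambda(f^ax,f^ax)\to K(f^bx,f^bx)$, whenever $\lambda$ is an outer link with right side $L(v,g_i(x,y))$, the projection $L'(x,y)\to K(x,x)$ is in $\Phi$, and $(L,a,0)\Rightarrow(L',b,k)$ for some $k$.
\end{enumerate}

The truth values of the atoms within one ray play the role of a $1$-type, and those of the atoms joining two different rays play the role of a table. Each instance of a rule of $\Sigma$ mentions at most one table, so $\Sigma$ is uniform at the level of rays. Since $f$ is the only function symbol in $\Sigma$, \emph{every map that commutes with $f$ sends instances of $\Sigma$ to instances of $\Sigma$}.

We examine the effect of adding witnesses on a pattern with $n+1$ rays. Let $\Omega=\{0,\ldots,n\}\times\N$, with $f\pt{i,k}=\pt{i,k+1}$. Ray $0$ stands for any ray built earlier, and rays $1,\ldots,n$ stand for the rays of the witnesses. Let $G$ be the implication graph of all instances of $\Sigma$ over $\Omega$. For $E\in\LL$ and $a,b\in\N$, the \emph{seeds} of $(E,a,b)$ are the following vertices of $G$.
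\begin{enumerate}
\item[(S1)] $L(v^*,\pt{i,0})$, for each link $E(x,y)\to L(v,g_i(x,y))$ of $\Phi$. Here $x^*=\pt{0,a}$, $y^*=\pt{0,b}$ and $g_j(x,y)^*=\pt{j,0}$.
\item[(S2)] $L(\pt{0,c},\pt{i,k})$, for each lift $K(x,x)\to L(x,y)$ of $\Phi$, each $c$ with $(K,c)\notin X$, and all $i\geq1$ and $k\in\N$.
\end{enumerate}
The seeds (S2) do not depend on $(E,a,b)$. Let $F(E,a,b)$ be the set of literals that have no argument on ray $0$ and are reachable in $G$ from a seed of $(E,a,b)$. The certificate is \emph{good} if the following conditions hold.
\begin{enumerate}
\item[(C1)] No literal $\ell$ has both a path to $\neg\ell$ and a path from $\neg\ell$ in $G$.
\item[(C2)] If outer links \eqref{eq:links} with $v=v'$ and numbers $h_x,h_y$ satisfy \eqref{eq:return}, then $(E,E',h_x,h_y)\in T$.
\item[(C3)] If $\ell\in F(E,a,b)$ and $\neg\ell\in F(E',a,b)$ for some $\ell$, then $(E,E',a,b)\in T$.
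\end{enumerate}

\begin{lemma}\label{lem:extract}
If $\Phi$ is satisfiable, then it has a good certificate.
\end{lemma}

\begin{proof}
Take a model $\str{A}$ of $\Phi$ and \eqref{eq:marker}, and put
\begin{align*}
T&=\{(E,E',a,b) : \str{A}\models\forall x\forall y\,\neg(E(f^ax,f^by)\wedge E'(f^ax,f^by))\},\\
X&=\{(K,a) : \str{A}\models\forall x\,\neg K(f^ax,f^ax)\}.
\end{align*}
These sets are upward closed, since $fx$ may be substituted for $x$ and $fy$ for $y$. Clearly $\str{A}$ satisfies (R1)--(R3), so Observation~\ref{obs:walk} applies to $\str{A}$.

We verify (R4) and (C2) together. Assume \eqref{eq:links} and \eqref{eq:return}. Let $s=f^{h_x}e_x$ and $t=f^{h_y}e_y$, where $e_x,e_y$ are elements of $\str{A}$ with $e_v=e_{v'}$, and let $z=g_i(s,t)$. If $E(s,t)$ holds, the first link gives $L(f^{h_v}e_v,z)$. Then \eqref{eq:return} gives $\neg L'(f^{h_{v'}}e_{v'},z)$, and the second link gives $\neg E'(s,t)$. Taking $e_x=e_y$ proves (R4). If $v=v'$, then $e_x$ and $e_y$ are arbitrary, which proves (C2).

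For (R5), suppose that $D_\lambda(f^ae,f^ae)$ holds. By \eqref{eq:marker} we have $L(f^ae,z)$ for some $z$. Hence $L'(f^be,f^kz)$ holds, and so does $K(f^be,f^be)$. Thus $\str{A}\models\Sigma$. It follows that, under any map from $\Omega$ to $\str{A}$ that commutes with $f$, truth is preserved along the paths of $G$. Such maps exist, so (C1) holds.

For (C3), suppose that $(E,E',a,b)\notin T$. Choose $s=f^ae_x$ and $t=f^be_y$ such that $E(s,t)$ and $E'(s,t)$ both hold. For each element $e$ of $\str{A}$, define a map $\theta_e$ by $\theta_e\pt{0,k}=f^ke$ and $\theta_e\pt{i,k}=f^kg_i(s,t)$ for $i\geq1$. Every seed of $(E,a,b)$ or $(E',a,b)$ is true under some $\theta_e$. For (S1) take $e=e_x$ or $e=e_y$. For (S2) take $e$ with $K(f^ce,f^ce)$, which exists because $(K,c)\notin X$. So every literal in $F(E,a,b)\cup F(E',a,b)$ is true under some $\theta_e$. As it has no argument on ray $0$, it is true under all of them. The union therefore contains no complementary pair.
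\end{proof}

Now let $(T,X)$ be a good certificate. We construct a model of $\Phi$ on $H$. The division into universe, witnesses and completion follows \cite{KK14}, except that the last two parts are repeated for each pair of terms.

\runin{Universe.}
List $H^2$ without repetitions as $(s_0,t_0),(s_1,t_1),\ldots$, in order of nondecreasing total size. Let $H_0$ be the ray of $o$, and obtain $H_{k+1}$ from $H_k$ by adding the rays of $g_1(s_k,t_k),\ldots,g_n(s_k,t_k)$. These rays are disjoint from $H_k$. We have $s_k,t_k\in H_k$, since the root of each is either $o$ or is built from a smaller pair. The union of the sets $H_k$ is $H$.

We assign truth values to the atoms over $H_k$ by induction on $k$, never changing a value. We maintain that all instances of $\Sigma$ over $H_k$ are true, and that all links are true at $(s_j,t_j)$ for $j<k$. For $k=0$ such an assignment exists by (C1), since $H_0$ is a copy of ray $0$ of $\Omega$.

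\runin{Witnesses.}
Suppose that the assignment over $H_k$ is given. Write $(s,t)=(s_k,t_k)$, and let $h_x,h_y$ be the heights of $s,t$. A literal over $H_{k+1}$ is \emph{old}, \emph{mixed} or \emph{new} if, respectively, both, one or none of its arguments lie in $H_k$. Mixed and new literals are called \emph{fresh}. We use two maps that preserve heights and commute with $f$. The map $\kappa:H_{k+1}\to\Omega$ sends every ray of $H_k$ to ray $0$, and the ray of $g_i(s,t)$ to ray $i$. The map $\eta:H_{k+1}\to H_k$ fixes $H_k$ and sends the added rays to $H_0$.

Let $\Delta$ be the implication graph formed by the instances of $\Sigma$ over $H_{k+1}$, the instances of the links at $(s,t)$, and their contrapositives. An instance of a link joins an old literal to a fresh one. Hence all edges between two old literals, or between two fresh literals, are instances of $\Sigma$. Steps and rules in one variable do not change the set of rays that a literal mentions, and projections do not enlarge it. An edge from an old literal to a fresh one is therefore of one of two kinds:
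\begin{enumerate}\itemsep0pt
\item[(i)] an instance $E(s,t)\to L(v[s,t],g_i(s,t))$ of a link;
\item[(ii)] an instance $K(r,r)\to L(r,q)$ of a lift, with $r\in H_k$ and $q\notin H_k$.
\end{enumerate}
Call a fresh literal \emph{required} if it is reachable in $\Delta$ from a true old literal by a path whose other vertices are all fresh. We make all required literals true.

\begin{claim}\label{cl:conflict}
No literal is required together with its negation.
\end{claim}

\begin{proof}
Suppose that $\ell$ and $\neg\ell$ are both required. Join a path for $\ell$ to the contrapositive of a path for $\neg\ell$. This gives a path
\[
\alpha\to\ell_1\to\cdots\to\ell_m\to\neg\beta,\qquad m\geq1,
\]
where $\alpha,\beta$ are true old literals and all $\ell_j$ are fresh. Its contrapositive is a path of the same kind, beginning with $\beta\to\neg\ell_m$. We call $\alpha\to\ell_1$ and $\beta\to\neg\ell_m$ the \emph{entry edges}. Each of them is of kind (i) or (ii).

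\runin{Case 1.} Some $\ell_j$ is new. If $\alpha\to\ell_1$ is of kind (i), with $\alpha=E(s,t)$, then $\kappa(\ell_1)$ is a seed of $(E,h_x,h_y)$. If it is of kind (ii), with $\alpha=K(r,r)$ and $r$ of height $c$, then $(K,c)\notin X$, because (R3) holds over $H_k$. Then $\kappa(\ell_1)$ is a seed of $(E,h_x,h_y)$ for every $E$, and we choose any $E$ for which $E(s,t)$ is true. In both cases $E(s,t)$ is true and $\kappa(\ell_j)\in F(E,h_x,h_y)$. The contrapositive path likewise gives $E'$ such that $E'(s,t)$ is true and $\neg\kappa(\ell_j)\in F(E',h_x,h_y)$. By (C3) we have $(E,E',h_x,h_y)\in T$. So an instance of (R2) over $H_k$ is false, a contradiction.

\medskip
In the remaining cases all $\ell_j$ are mixed. An edge between mixed literals is an instance of a step, because every other rule of $\Sigma$ has a side with only one variable. Hence there are a root $w\in H_k$ and a root $z=g_i(s,t)$, both independent of $j$, such that $\ell_j=L_j(f^{a_j}w,f^{b_j}z)$ and
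\begin{equation}\label{eq:path}
(L_1,a_1,b_1)\Rightarrow(L_m,a_m,b_m).
\end{equation}
An entry edge of kind (i) comes from an outer link with this index $i$, and the corresponding number $b_1$ or $b_m$ is $0$.

\runin{Case 2.} Both entry edges are of kind (i). They come from links \eqref{eq:links}, with $\alpha=E(s,t)$ and $\beta=E'(s,t)$, and \eqref{eq:path} is precisely \eqref{eq:return}. If $s$ and $t$ lie on the same ray, then the instance of (R4) at $x=w$ is false. If they do not, then $v=v'$, since $v[s,t]$ and $v'[s,t]$ both lie on the ray of $w$. Then $(E,E',h_x,h_y)\in T$ by (C2), and an instance of (R2) over $H_k$ is false. Either way we have a contradiction.

\runin{Case 3.} Exactly one entry edge is of kind (i). By symmetry, let it be $\alpha\to\ell_1$, and let $\lambda$ be its link. Then $v[s,t]=f^{a_1}w$, so the projection added for $\lambda$ makes $D_\lambda(f^{a_1}w,f^{a_1}w)$ true. The edge $\ell_m\to\neg\beta$ is an instance of a projection $L_m(x,y)\to K(x,x)$, with $\neg\beta=K(f^{a_m}w,f^{a_m}w)$. By \eqref{eq:path} and (R5), the literal $\neg\beta$ is true, a contradiction.

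\runin{Case 4.} Both entry edges are of kind (ii). Then the whole path consists of instances of $\Sigma$. Its image under $\eta$ leads from $\alpha$ to $\neg\beta$ through instances of $\Sigma$ over $H_k$. These are all true, so $\neg\beta$ is true, a contradiction.
\end{proof}

\runin{Completion.}
Call a literal \emph{settled} if it is old, or if it or its negation is required. Every atom that is not settled receives the truth value of its image under $\eta$.

\begin{claim}\label{cl:complete}
All implications in $\Delta$ are true.
\end{claim}

\begin{proof}
Suppose that $\ell\to\ell'$ is an edge with $\ell$ true and $\ell'$ false. Assume first that $\ell$ is settled, so that it is old or required. If $\ell'$ were fresh, it would be required and hence true. So $\ell'$ is old. By the induction hypothesis $\ell$ is not old, so it is required. But the edge $\neg\ell'\to\neg\ell$ shows that $\neg\ell$ is required too, contrary to Claim~\ref{cl:conflict}.

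Thus $\ell$ is not settled. The same argument applied to $\neg\ell'\to\neg\ell$ shows that $\ell'$ is not settled. The edge is therefore an instance of $\Sigma$, and its image under $\eta$ is a false instance of $\Sigma$ over $H_k$. This is impossible.
\end{proof}

This finishes the induction. The union of the assignments satisfies all instances of (R1) and of the links, so it is a model of $\Phi$. Together with Lemma~\ref{lem:extract}, this characterizes satisfiability.

\begin{theorem}\label{thm:cert}
The system $\Phi$ is satisfiable iff it has a good certificate.
\end{theorem}

\section{Decidability of $\KS$}\label{sec:dec}

It remains to recognize good certificates. A vertex of $G$ is described by two heights and a finite amount of other data. Its edges, however, go beyond the moves of a VASS, because rules in one variable compare the two heights. For example, steps can move units from the first counter to the second and return them doubled. This leads from $(a,0)$ to $(b,0)$ exactly when $a\leq b\leq 2a$, and (R4) turns that condition into a test. Arbitrary semilinear tests would make reachability undecidable, as they include tests for zero. Our tests have an additional property.

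A set $Y\subseteq\N^2$ is \emph{stable} if it is semilinear and $(a,b)\in Y$ implies $(a+1,b+1)\in Y$. Thus $a=b$ defines a stable set, while $a=0$ does not. A \emph{stable machine} is a nondeterministic machine with finite control and two counters $a,b\in\N$. Its instructions increment a counter, decrement a positive counter, or check that $(a,b)$ belongs to a given stable set. A failed check blocks the run.

\begin{lemma}\label{lem:shape}
If $Y$ is stable, then $\{(m,d)\in\N^2 : (m,m+d)\in Y\}$ is, effectively, a finite union of sets $(m_0,d_0)+C$, where $m_0,d_0\in\N$ and $C\subseteq\N^2$ is defined either by $d=0$, or by
\[
p\mid d\quad\text{and}\quad pm\geq qd
\]
for some integers $p\geq1$ and $q\geq0$.
\end{lemma}

\begin{proof}
Let $\mu(d)$ be the least $m$ with $(m,m+d)\in Y$, if there is one. By stability, $(m,m+d)\in Y$ iff $\mu(d)$ is defined and $m\geq\mu(d)$. The set of pairs $(d,\mu(d))$ is Presburger definable, and so it is a finite union of linear sets. Consider one of them. Since it is the graph of a partial function, each nonzero period $(p,q)$ has $p\geq1$, and any two periods $(p,q)$ and $(p',q')$ satisfy $p'q=pq'$. All periods are thus nonnegative integer multiples of one vector. A finitely generated submonoid of $\N$ is a finite union of points and arithmetic progressions. Hence the graph of $\mu$ is, effectively, a finite union of points $(d_0,m_0)$ and of sets $(d_0,m_0)+\N(p,q)$ with $p\geq1$. Closing these upwards in $m$ gives sets of the two stated forms.
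\end{proof}

\begin{lemma}\label{lem:runs}
Given a stable machine and a semilinear set $S$ of quadruples of its configurations, it is decidable whether there is $(\gamma_1,\delta_1,\gamma_2,\delta_2)\in S$ such that $\delta_1$ is reachable from $\gamma_1$ and $\delta_2$ is reachable from $\gamma_2$.
\end{lemma}

\begin{proof}
We first change coordinates to $m=\min(a,b)$ and $d=|a-b|$. A flag in the control says which of $a,b$ is the upper counter, with value $m+d$. The flag may be switched when $d=0$. An increment or decrement of the upper counter adds $(0,1)$ or $(0,-1)$ to $(m,d)$. For the lower counter it adds $(1,-1)$ or $(-1,1)$. Switching the flag when needed, we can simulate every original update while keeping $m,d\geq0$. The set $S$ remains semilinear in the new coordinates.

Apply Lemma~\ref{lem:shape} to each stable set of the machine and to its converse. A check for $(m_0,d_0)+C$ is performed by subtracting $(m_0,d_0)$, checking for $C$, and adding $(m_0,d_0)$ back. Let $p\geq1$ be a common multiple of all moduli that occur, and keep $d\bmod p$ in the control. After scaling the inequalities, the only checks left are
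\[
pm\geq q_1d,\quad\ldots,\quad pm\geq q_rd,\qquad d=0,
\]
where $0\leq q_1<\cdots<q_r$. \emph{Each check in this list implies all earlier ones.}

We simulate this machine by a VASS with nested zero tests. Its counters are, in order,
\[
e_1^-,\ldots,e_r^-,\ d,\ m,\ e_1^+,\ldots,e_r^+,
\]
followed by eight storage counters. We maintain the equations $e_j^+-e_j^-=pm-q_jd$. When an update of $(m,d)$ increases the right side, the increase is added to $e_j^+$. When it decreases the right side, the amount of the decrease is added to $e_j^-$. In addition, $e_j^+$ and $e_j^-$ may be decremented together at any time. So $e_j^-$ can be brought to zero iff $pm\geq q_jd$. By the implications noted above, the check $pm\geq q_jd$ is simulated exactly by testing the first $j$ counters for zero. In the same way, $d=0$ is simulated by testing the first $r+1$ counters, and $m=d=0$ by testing the first $r+2$.

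Since $S$ is a finite union, we may assume that the control states of the four configurations are fixed, and that their eight counter values range over a linear set. The VASS starts with all counters zero, and generates an arbitrary member of this linear set in the storage counters. For $i=1$ and then for $i=2$ it does the following, always maintaining the counters $e_j^\pm$ and the residue of $d$.
\begin{enumerate}\itemsep0pt
\item It moves any number of units from the two storage counters of $\gamma_i$ to $m$ and $d$, respectively.
\item It simulates the machine from the control state of $\gamma_i$ to that of $\delta_i$.
\item Any number of times, it decrements $m$ or $d$ together with the corresponding storage counter of $\delta_i$. Then it checks that $m=d=0$.
\end{enumerate}
Finally it enters a distinguished state.

After the generation, each storage counter is used in only one of these phases. If all storage counters are zero at the end, then the $i$-th simulation started exactly in $\gamma_i$ and ended exactly in $\delta_i$. Conversely, two such runs allow the VASS to empty the storage counters. It can then empty the counters $e_j^\pm$ as well, since $m=d=0$. The required quadruple thus exists iff the distinguished state is reachable with all counters zero. This is decidable by Theorem~\ref{thm:R}.
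\end{proof}

\begin{lemma}\label{lem:check}
Given $\Phi$ and a certificate, it is decidable whether the certificate is good.
\end{lemma}

\begin{proof}
By Observation~\ref{obs:walk}, condition (C2) is a sentence of Presburger arithmetic. For the other two conditions we describe $G$ by a stable machine.

The main control states are the triples $(L,i,j)$ with $L\in\LL$ and $0\leq i,j\leq n$. Together with counter values $a,b$, such a state \emph{represents} the vertex $L(\pt{i,a},\pt{j,b})$. The machine passes between main states by the following routines, each of which replaces the literal on the left side of a rule by the one on the right side.
\begin{enumerate}
\item For a step, subtract the exponents on its left side from the counters, and then add those on its right side.
\item For a projection, change $b$ arbitrarily, check $a=b$, and set $j:=i$.
\item For a lift, check $i=j$ and $a=b$, and then change $j$ and $b$ arbitrarily.
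\item The rules (R3) and (R4) and their contrapositives have the form $L(f^cx,f^dx)\to L'(f^cx,f^dx)$. For fixed $L,L'$, let $Y$ be the set of all pairs $(c+k,d+k)$, $k\in\N$, arising from these rules. It is stable and can be computed, by Observation~\ref{obs:walk}. Check $i=j$ and $(a,b)\in Y$.
\item The rules (R5) and their contrapositives have the form $L(f^cx,f^cx)\to L'(f^dx,f^dx)$. Define a stable set $Y$ in the same way. Check $i=j$ and $a=b$, change $b$ arbitrarily, check $(a,b)\in Y$, change $a$ arbitrarily, and check $a=b$.
\end{enumerate}
We also include the mirror image of each routine, in which the two argument positions exchange their roles. Each completed routine follows an edge of $G$. Conversely, for every edge of $G$ and every configuration representing its source, some routine leads to a configuration representing its target. By Lemma~\ref{lem:runs}, we can therefore decide whether a given semilinear set of quadruples of vertices contains some $(\ell_1,\ell_1',\ell_2,\ell_2')$ with paths from $\ell_1$ to $\ell_1'$ and from $\ell_2$ to $\ell_2'$.

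Condition (C1) fails iff this is so for the set of all quadruples $(\ell,\neg\ell,\neg\ell,\ell)$. Condition (C3) fails iff it is so for the set of all $(\sigma,\ell,\sigma',\neg\ell)$ such that $\ell$ has no argument on ray $0$ and, for some $(E,E',a,b)\notin T$, the literals $\sigma$ and $\sigma'$ are seeds of $(E,a,b)$ and $(E',a,b)$, respectively. Both sets are Presburger definable.
\end{proof}

\begin{theorem}\label{thm:main}
The satisfiability problem for $\KS$ is decidable.
\end{theorem}

\begin{proof}
Given $\varphi$, compute the system $\Phi$ of Section~\ref{sec:cert}, and run two procedures in parallel. The first looks for a proof of $\neg\varphi$ in a complete calculus for first-order logic. The second enumerates certificates and tests them using Lemma~\ref{lem:check}. The first succeeds iff $\varphi$ is unsatisfiable. By Proposition~\ref{prop:nf} and Theorem~\ref{thm:cert}, the second finds a good certificate iff $\varphi$ is satisfiable.
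\end{proof}

\begin{corollary}
Let $\Pi$ be a quantifier prefix. Satisfiability for $\Kr{\Pi}$ is decidable iff $\Pi$ has the form $\exists^*\forall^*\exists^*$ or $\forall\exists\forall\exists^*$.
\end{corollary}

\begin{proof}
Decidability is given by \cite{Mas64} and Theorem~\ref{thm:main}. Let $\Pi$ have neither form, and delete its trailing existential quantifiers. The remaining word has a subsequence $\forall\exists\forall$ that ends at its last letter, and it has at least one more letter. It therefore has one of $\exists\forall\exists\forall$, $\forall\exists\exists\forall$, $\forall\forall\exists\forall$, $\forall\exists\forall\forall$ as a subsequence. The Krom classes of these four prefixes are undecidable \cite{Aan71,AL73}. Adding vacuous quantifiers reduces the relevant one to $\Kr{\Pi}$.
\end{proof}

\section{$\mathrm{PSPACE}$-hardness of $\KO$}\label{sec:hard}

The rules (R4) reflect an ability that the last quantifier adds: a sentence can measure the distance between two terms on a ray without losing them. We now use this for a lower bound.

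A \emph{residue automaton} has finitely many states, among them an initial state $q_0$ and a final state $q_F$, and one counter $d$, initially $0$. A transition either increments $d$ or checks that $d\equiv r\pmod p$, where $0\leq r<p$ are written in unary. The next lemma is obtained by the method that G\"oller and Lohrey \cite{GL13} developed for one-counter processes.

\begin{lemma}\label{lem:residue}
Reachability of the final state of a residue automaton is $\mathrm{PSPACE}$-hard.
\end{lemma}

\begin{proof}
We use two known facts. First, for every language $W$ in $\mathrm{PSPACE}$ there are a finite automaton $\mathcal{B}$, a polynomial $\pi$ and a logspace computable function $\chi$ with values in $\{0,1\}$ such that $w\in W$ iff $\mathcal{B}$ accepts the word
\[
\chi(w,0)\,\chi(w,1)\cdots\chi(w,2^m-1).
\]
Here $m=\pi(|w|)$, and the second argument is written with $m$ binary digits \cite{HLSVW93}; see also \cite{GL13}. Second, if $p_1,\ldots,p_m$ are the first $m$ primes, then the binary digits of a number $d<p_1\cdots p_m$ can be computed in logarithmic space from its residues modulo these primes \cite{CDL01}.

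Hence there is a logspace machine that, given $w$ and the residues of $d<2^m$ in fields of fixed width, computes $\chi(w,d)$ and tells whether $d=2^m-1$. Fix $w$. The states of our residue automaton, other than $q_F$, are the pairs consisting of a state of $\mathcal{B}$ and a configuration of this machine, not including the contents of its input tape. When the machine reads from the $j$-th field, the automaton branches on the checks $d\equiv r\pmod{p_j}$. Other moves use the trivial check modulo $1$. When the machine halts, the bit $\chi(w,d)$ is passed to $\mathcal{B}$. If $d<2^m-1$, the counter is incremented and the machine restarted. Otherwise the automaton enters $q_F$, provided that $\mathcal{B}$ is in an accepting state. This automaton is computable in polynomial time, and it can reach $q_F$ iff $w\in W$.
\end{proof}

\begin{theorem}
The satisfiability problem for $\KO$ is $\mathrm{PSPACE}$-hard, even if all clauses are Horn and all relation symbols are binary.
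\end{theorem}

\begin{proof}
Given a residue automaton, we write a sentence with prefix $\forall x\exists u\forall y\exists z$. It has a symbol $P_q$ for each state $q$, and the unit clauses $P_{q_0}(x,x)$ and $\neg P_{q_F}(x,y)$. An increment from $q$ to $q'$ contributes the clause $P_q(x,y)\to P_{q'}(u,y)$. A transition $e$ from $q$ to $q'$ that checks $d\equiv r\pmod p$ contributes symbols $S_{e,j}$, indexed by the residues $j$ modulo $p$, and the clauses
\[
P_q(x,y)\to S_{e,0}(y,z),\qquad S_{e,j}(x,y)\to S_{e,j+1}(u,y),\qquad S_{e,r}(x,z)\to P_{q'}(x,y).
\]
Skolemize with $u=fx$ and $z=g(x,y)$. We claim that the least Herbrand model of all clauses other than $\neg P_{q_F}(x,y)$ is given by
\begin{align*}
P_q&=\{(f^dt,t) : t\in H,\ (q,d)\text{ is reachable}\},\\
S_{e,j}&=\{(f^kt,g(f^dt,t)) : t\in H,\ (q,d)\text{ is reachable},\ k\equiv j \!\!\pmod p\},
\end{align*}
where in the second line $q$ is the source of $e$ and $p$ is its modulus. All the listed atoms are derivable, by induction on the length of a run and on $k$. The listed relations also satisfy the clauses. This is immediate except for the last clause of a check $e$. There, $S_{e,r}(s,g(s,t))$ implies that $s=f^kt=f^dt$, where $(q,d)$ is reachable and $k\equiv r\pmod p$. So $d=k$, the check succeeds, and $P_{q'}(s,t)$ holds.

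The sentence is therefore satisfiable iff $q_F$ is unreachable. As $\mathrm{PSPACE}$ is closed under complement, the theorem follows from Lemma~\ref{lem:residue}.
\end{proof}

\begin{thebibliography}{99}\itemsep0pt

\bibitem{Aan71}
S.~O. Aanderaa. On the decision problem for formulas in which all disjunctions are binary. In \emph{Proceedings of the Second Scandinavian Logic Symposium}. North-Holland, 1971.

\bibitem{AL73}
S.~O. Aanderaa and H.~R. Lewis. Prefix classes of Krom formulas. \emph{Journal of Symbolic Logic} 38, 1973.

\bibitem{APT79}
B.~Aspvall, M.~F. Plass and R.~E. Tarjan. A linear-time algorithm for testing the truth of certain quantified Boolean formulas. \emph{Information Processing Letters} 8, 1979.

\bibitem{Bor71}
E.~B\"orger. \emph{Reduktionstypen in Krom- und Hornformeln}. Dissertation, Universit\"at M\"unster, 1971.

\bibitem{BGG97}
E.~B\"orger, E.~Gr\"adel and Y.~Gurevich. \emph{The Classical Decision Problem}. Springer, 1997.

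\bibitem{CDL01}
A.~Chiu, G.~Davida and B.~Litow. Division in logspace-uniform $\mathrm{NC}^1$. \emph{RAIRO Theoretical Informatics and Applications} 35, 2001.

\bibitem{DL84}
L.~Denenberg and H.~R. Lewis. The complexity of the satisfiability problem for Krom formulas. \emph{Theoretical Computer Science} 30, 1984.

\bibitem{GS66}
S.~Ginsburg and E.~H. Spanier. Semigroups, Presburger formulas, and languages. \emph{Pacific Journal of Mathematics} 16, 1966.

\bibitem{GL13}
S.~G\"oller and M.~Lohrey. Branching-time model checking of one-counter processes and timed automata. \emph{SIAM Journal on Computing} 42, 2013.

\bibitem{GKV97}
E.~Gr\"adel, P.~G. Kolaitis and M.~Y. Vardi. On the decision problem for two-variable first-order logic. \emph{Bulletin of Symbolic Logic} 3, 1997.

\bibitem{GCL25}
R.~Guttenberg, W.~Czerwi\'nski and S.~Lasota. Reachability and related problems in vector addition systems with nested zero tests. In \emph{LICS}, 2025.

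\bibitem{HK14}
L.~Hella and A.~Kuusisto. One-dimensional fragment of first-order logic. In \emph{Advances in Modal Logic} 10, 2014.

\bibitem{HLSVW93}
U.~Hertrampf, C.~Lautemann, T.~Schwentick, H.~Vollmer and K.~W. Wagner. On the power of polynomial time bit-reductions. In \emph{Structure in Complexity Theory}, 1993.

\bibitem{KK14}
E.~Kiero\'nski and A.~Kuusisto. Complexity and expressivity of uniform one-dimensional fragment with equality. In \emph{MFCS}, 2014.

\bibitem{Kro70}
M.~R. Krom. The decision problem for formulas in prenex conjunctive normal form with binary disjunctions. \emph{Journal of Symbolic Logic} 35, 1970.

\bibitem{LS04}
J.~Leroux and G.~Sutre. On flatness for 2-dimensional vector addition systems with states. In \emph{CONCUR}, 2004.

\bibitem{Mas64}
S.~Yu. Maslov. An inverse method of establishing deducibilities in the classical predicate calculus. \emph{Soviet Mathematics Doklady} 5, 1964.

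\bibitem{Rei08}
K.~Reinhardt. Reachability in Petri nets with inhibitor arcs. \emph{Electronic Notes in Theoretical Computer Science} 223, 2008.

\end{thebibliography}

\end{document}
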